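\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Db}{\overline{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{\huge \bf Complete stable minimal surfaces in spheres and in arbitrary Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $(M,g)$ be a complete Riemannian manifold of dimension at least seven. We prove that every tangent $2$-plane of $M$ is tangent to a complete, stable, minimally immersed copy of $\R^2$. No assumption is made on the curvature of $M$. The surface is conformally a disc, so its space of $L^2$-harmonic $1$-forms is infinite dimensional. We deduce that round spheres contain complete stable minimal submanifolds of every dimension $m\geq2$ and every codimension $k\geq6$. For $k\geq7$ they can be chosen to carry $L^2$-harmonic forms of any given degree $0<p<m$. Thus Simons' instability theorem fails for complete submanifolds. Moreover a positive lower bound on the isotropic curvature does not bound the intrinsic radius of stable minimal discs.
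\end{abstract}

\section*{Introduction}

A minimal immersion $u:\Sigma\rightarrow(M,g)$ is called stable if the second variation of volume
\begin{equation}\label{Q}
Q_u(V)=\int_\Sigma\Big(|\nabla^\perp V|^2-|A_V|^2-\sum_i g(R(V,e_i)e_i,V)\Big)\dvol_{u^*g}
\end{equation}
is non-negative for every compactly supported normal field $V$. Here $A_V$ is the shape operator and $\{e_i\}$ is an orthonormal tangent frame. Positive curvature works against stability. The basic instance is the theorem of Simons \cite{Simons} that a round sphere contains no closed stable minimal submanifold of positive dimension and codimension; see also Lawson and Simons \cite{LS}.

For complete non-compact submanifolds, most of what is known concerns two-sided hypersurfaces. No stable one exists in a closed manifold of positive sectional curvature and dimension at most six, by work of Schoen and Yau \cite{SY}, Shen and Ye \cite{ShenYe}, Chodosh, Li and Stryker \cite{CLS} and Catino, Mastrolia and Roncoroni \cite{CMR}. In $\R^n$ with $n\leq7$ the only stable ones are hyperplanes, the last case being due to Hong, Li and Wang \cite{HLW}. Where no classification is available, one can still study $L^2$-harmonic forms. Palmer \cite{Palmer} and Miyaoka \cite{Miyaoka} showed that stability and non-negative sectional curvature force these to vanish in degree one, and Tanno \cite{Tanno} asked about the higher degrees. Bei and Pipoli \cite{BP} proved vanishing theorems for spinors and, under a condition on the principal curvatures, for $p$-forms. Their ambient spaces include round spheres, pinched manifolds and Berger spheres. Behind these results lies the following question:\\

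Does positive curvature, for instance that of the round sphere, exclude complete stable minimal submanifolds? If not, does it at least force their $L^2$-harmonic forms to vanish?\\

The closest earlier result in the negative direction is due to Maximo, Reiser and Semola \cite[Th. D]{MRS}, following a local example in \cite{CLS}. They construct a special closed $4$-manifold of positive Ricci curvature that contains a complete stable minimal hypersurface. We know of no earlier example in a round sphere, in any codimension. In this paper we show that in higher codimension both parts of the question have a negative answer, and that no curvature condition can change this.

The paper is organized as follows. The first section collects the linear analysis that we need, all of which takes place on the hyperbolic plane $(\HH,g_\HH)$. In the second section we construct a minimal plane in $\R^7$ whose stability operator has positive spectrum, and we transplant it, at a small scale, into an arbitrary manifold. This gives our main result, see Th. \ref{model}, Th. \ref{transplant} and the proof that follows them.

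\begin{teo}\label{main}
Let $(M,g)$ be a complete Riemannian manifold of dimension $n\geq7$, let $x_0\in M$ and let $\pi\subset T_{x_0}M$ be a $2$-plane. Then there exists a conformal minimal immersion $u:\HH\rightarrow(M,g)$, tangent to $\pi$ at $x_0$, which is complete and stable. Its space of $L^2$-harmonic $1$-forms is infinite dimensional. Moreover:
\begin{enumerate}
\item Given a continuous function $W:M\rightarrow(0,\infty)$, we can arrange that
$$Q_u(V)\geq\int_\HH(W\circ u)|V|^2\dvol_{u^*g}$$
for all compactly supported normal fields $V$.
\item If $M$ is closed, we can also arrange that $u$ has bounded second fundamental form and that $u^*g$ is bi-Lipschitz equivalent to $g_\HH$.
\end{enumerate}
\end{teo}

The third section is devoted to examples. It contains the following consequences:
\begin{itemize}
\item For $n\geq7$ the round sphere $\Sp^n$ contains a complete stable minimal surface. So does $\Sp^n$ with any other metric, pinched or not.
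\item The round $\Sp^7$ contains stable minimal discs of arbitrarily large intrinsic radius. A radius bound for stable discs under positive isotropic curvature has been proposed as a route to the topology of such manifolds, see Gromov \cite{Gromov} and Fraser \cite{Fraser}. In its intrinsic form that bound is therefore false.
\end{itemize}

In the fourth section we pass to submanifolds of higher dimension, see Th. \ref{product}.

\begin{teo}\label{spheres}
Let $m\geq2$.
\begin{enumerate}
\item For every $k\geq6$ the round sphere $\Sp^{m+k}$ contains a complete, oriented, stable, minimally immersed submanifold of dimension $m$ with bounded second fundamental form.
\item If $k\geq7$ and $1\leq p\leq m-1$, it can be chosen so that its space of $L^2$-harmonic $p$-forms is infinite dimensional.
\end{enumerate}
\end{teo}

We do not settle the case of hypersurfaces in spheres of large dimension, which is raised in \cite{CMR} and is the setting of \cite{BP}. Our construction uses the curvature of the normal bundle in an essential way. Th. \ref{main} is false for $n=3$ by \cite{SY}, and we do not decide the cases $n=4,5,6$.

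Several ingredients come from earlier work. That exponential volume growth can outweigh a positive potential is the mechanism of \cite{CLS} and \cite{MRS}. Writing the second variation in terms of Cauchy--Riemann operators goes back to Simons \cite{Simons} and Micallef \cite{Micallef}. Stable non-holomorphic surfaces in flat tori were obtained by deforming holomorphic curves by Arezzo and Micallef \cite{AM}. The structure equations in Lemma \ref{construction} are those of Calabi's isotropic surfaces \cite{Calabi}. The weighted Cauchy kernel and Cartan's development of curves are classical.

\section{Cauchy--Riemann operators on the hyperbolic plane}

Let $\HH=\{z=x+iy:\ y>0\}$, with metric $g_\HH=y^{-2}|dz|^2$ and area form $\mu=y^{-2}dx\wedge dy$. Unless another measure is written, integrals are taken w.r.t. $\mu$, and $\|\cdot\|$ is the norm of $L^2(\HH,\mu)$. We use the orthonormal frame $E_1=y\partial_x$, $E_2=y\partial_y$ and we set
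$$D:=E_2-iE_1=-2iy\,\partial_{\bar z},\qquad \Db:=E_2+iE_1,\qquad \varpi:=\frac{dz}{2iy}.$$
Thus $\varpi(D)=0$, $\varpi(\Db)=1$ and $\mu(D,\Db)=-2i$. With $\Delta=y^2(\partial_x^2+\partial_y^2)$ we have
\begin{equation}\label{basic}
[D,\Db]=\Db-D,\qquad \Delta=(D-1)\Db,\qquad \int(Df_1)f_2=-\int f_1\,(D-1)f_2,
\end{equation}
the last identity holding when $f_1f_2$ has compact support. For a vector valued function $\phi$ and a matrix valued $1$-form $\omega$, the first identity gives
\begin{equation}\label{closed}
\big(d(\phi\varpi)+\omega\wedge\phi\varpi\big)(D,\Db)=\big(D-1+\omega(D)\big)\phi.
\end{equation}
Since $(D-b)(y^bf)=y^bDf$, the operator $D-b$ is the Cauchy--Riemann operator on differentials of weight $b$, written in a unitary frame. For $b=\frac12$ it is one half of the spin-Dirac operator of $\HH$.

The maps $z\mapsto x_1+y_1z$, with $x_1\in\R$ and $y_1>0$, act simply transitively on $\HH$ and preserve $E_1$ and $E_2$. We denote by $|f|_k$ and $|f|_{k,1/2}$ the suprema, over all these maps $\gamma$, of the $C^k$ and $C^{k,1/2}$ norms of $f\circ\gamma$ on the unit ball centred at $o:=i$. The corresponding Banach spaces are $C^k_b$ and $C^{k,1/2}_b$. The norms of a $1$-form are those of its components in the frame $E_1,E_2$. The interior Schauder estimate for $\partial_{\bar z}$ gives
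\begin{equation}\label{schauder}
|f|_{k,1/2}\leq C_{k,b}\big(|(D-b)f|_k+|f|_0\big),\qquad k\geq1,
\end{equation}
whenever $f\in C^0_b$ and the distribution $(D-b)f$ lies in $C^k_b$.

We call a linear operator on $C^0_b$ {\em tame} if it is bounded and sends bounded sequences that converge locally uniformly to sequences that converge locally uniformly, to the image of the limit. Multiplication by an element of $C^0_b$ is tame. Sums, products and norm limits of tame operators are tame. Right inverses are understood in the sense of distributions.

\begin{teo}\label{linear}
The following properties hold.
\begin{enumerate}
\item If $0\leq b\leq\frac12$ then $\|(D-b)s\|\geq(\frac12-b)\|s\|$ for every $s\in C^1_c(\HH,\CC)$.
\item If $0<b<2$ then $D-b$ has a tame right inverse $T_b$, which is also bounded on each $C^k_b$.
\item Let $\Lambda$ be a constant diagonal matrix with entries in $(0,2)$. If $E$ is a matrix with entries in $C^0_b$ and $|E|_0$ is small enough, depending only on $\Lambda$, then $D-\Lambda+E$ has a tame right inverse.
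\end{enumerate}
\end{teo}

\begin{proof}
The quantity $\|(D-b)s\|^2-(\frac12-b)^2\|s\|^2$ is an affine function of $b$. It is non-negative at $b=\frac12$. It is also non-negative at $b=0$, because Hardy's inequality gives
\begin{equation}\label{hardy}
\|Ds\|^2=\|ds\|^2\geq\int|\partial_ys|^2\,dx\,dy\geq\tfrac14\|s\|^2.
\end{equation}
This proves the first point. For the second one, write $w=w_1+iw_2$ and put
$$T_b\zeta(z):=\frac{iy^b}{2\pi}\int_\HH\frac{w_2^{-1-b}\,\zeta(w)}{z-w}\left(\frac{w-\bar w}{z-\bar w}\right)^2dw_1dw_2.$$
The substitution $w\mapsto x+yw$ turns this into $\int_\HH k_b(w)\zeta(x+yw)\,dw_1dw_2$, where
$$|k_b(w)|=\frac2\pi\,\frac{w_2^{1-b}}{|w-i|\,|w+i|^2}.$$
This kernel is integrable near the real axis since $b<2$, and at infinity since $b>0$. Hence $T_b$ is bounded on $C^0_b$, and it is tame by dominated convergence. The squared factor is holomorphic in $z\in\HH$ and equals $1$ at $z=w$. Therefore $\partial_{\bar z}(y^{-b}T_b\zeta)=\frac i2y^{-1-b}\zeta$, that is $(D-b)T_b\zeta=\zeta$. Boundedness on $C^k_b$ follows from \eqref{schauder}. For the third point let $T_\Lambda$ be the diagonal right inverse of $D-\Lambda$ and take $T_\Lambda\sum_{j\geq0}(-ET_\Lambda)^j$.
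\end{proof}

We also need the fact that bounded $2$-forms on $\HH$ have bounded primitives. Let $(r,\vartheta)$ be geodesic polar coordinates centred at $o$, so that $\mu=\sinh r\,dr\wedge d\vartheta$. Define
$$Sf(x,y):=\int_1^\infty f(x,ty)\frac{dt}{t^2},\qquad If:=\left(\int_0^rf(t,\vartheta)\sinh t\,dt\right)d\vartheta.$$

\begin{lemma}\label{primitive}
The operator $S$ is bounded on each $C^k_b$ and $d(Sf\,\frac{dx}{y})=f\mu$. Moreover $|If|_1\leq C|f|_1$.
\end{lemma}

\begin{proof}
We have $E_2Sf=SE_2f$ and $E_1Sf=\int_1^\infty(E_1f)(x,ty)t^{-3}dt$, and similarly for higher derivatives. The formula for the differential follows from $y^{-1}Sf=\int_y^\infty f(x,t)t^{-2}dt$.

In normal coordinates $\zeta$ centred at $o$ we have
$$If=\left(\int_0^1t\,(jf)(t\zeta)\,dt\right)(\zeta_1d\zeta_2-\zeta_2d\zeta_1),\qquad j(\zeta)=\frac{\sinh|\zeta|}{|\zeta|},$$
which gives the estimate on $\{r\leq1\}$. On $\{r\geq1\}$ the unit form $\sinh r\,d\vartheta$ has bounded covariant derivative, and $If=f_1\sinh r\,d\vartheta$ with $f_1=(\sinh r)^{-1}\int_0^rf\sinh t\,dt$. Clearly $|f_1|+|\partial_rf_1|\leq C|f|_0$. Finally
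$$\frac{|\partial_\vartheta f_1|}{\sinh r}\leq\frac{C|f|_1}{\sinh^2r}\int_0^r\sinh^2t\,dt\leq C|f|_1.\qedhere$$
\end{proof}

Our construction starts from two bounded harmonic spinors without common zeros.

\begin{lemma}\label{spinors}
There exist $p,q\in\bigcap_kC^k_b$ such that $(D-\frac12)p=(D-\frac12)q=0$ and $\inf(|p|^2+|q|^2)>0$. They can be chosen so that
\begin{equation}\label{mean}
\tfrac14S\big(|p|^2(|p|^2+|q|^2)\big)=c_0+D\psi,
\end{equation}
where $c_0>0$ is a constant and $\psi$ is a smooth complex function with bounded real part.
\end{lemma}

\begin{proof}
Let $\HH/\Gamma$ be the closed Riemann surface of genus three with equation $w^2=t^8-1$. The holomorphic forms $dt/w$ and $t^2dt/w$ have only double zeros, which lie over $t=\infty$ and $t=0$ respectively. Their lifts to $\HH$ can therefore be written as $P_1^2dz$ and $P_2^2dz$, with $P_1$ and $P_2$ holomorphic and without common zeros. Put $p=y^{1/2}P_1$ and $q=y^{1/2}P_2$. The functions $|p|^2$ and $|q|^2$ are smooth and $\Gamma$-invariant, so their sum lies between two positive constants. The derivative bounds follow from \eqref{schauder}.

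Let $c_0>0$ be the mean value of $w_0:=\frac14|p|^2(|p|^2+|q|^2)$ on $\HH/\Gamma$. Then $w_0=c_0+\Delta v$ for a real $\Gamma$-invariant function $v$. By Lemma \ref{primitive} the real form $(Sw_0-c_0)\frac{dx}{y}-*dv$ is closed, hence equal to $d\chi$ for a real function $\chi$. We evaluate on $iD$ and use $\frac{dx}{y}(D)=-i$ and $(*dv)(D)=iDv$. This gives $Sw_0-c_0+Dv=iD\chi$, so we can take $\psi=-v+i\chi$.
\end{proof}

\section{Applications to stable minimal surfaces}

We denote by $\xi\cdot\xi'$ the complex bilinear extension to $\CC^n$ of the scalar product of $\R^n$. A map $F:\HH\rightarrow\R^n$ is conformal and harmonic if and only if $\phi_0:=\Db F$ satisfies $\phi_0\cdot\phi_0=0$ and $(D-1)\phi_0=0$. If moreover $\phi_0$ has no zeros, then $F$ is a minimal immersion and $D$ preserves the sections of the bundle
$$L:=\{\xi\in\CC^n:\ \xi\cdot\phi_0=0\}.$$
By conformal invariance, \eqref{Q} can then be computed with the hyperbolic metric:
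\begin{equation}\label{QF}
Q_F(V)=\int\big(|(dV)^\perp|^2-|(dV)^\top|^2\big).
\end{equation}

\begin{defi}
A {\em model} is a conformal harmonic map $F:\HH\rightarrow\R^n$ such that $|\phi_0|$ lies between two positive constants and:
\begin{enumerate}
\item[(M1)] there is $c>0$ such that $Q_F(V)\geq c\|V\|^2$ for all compactly supported normal fields $V$;
\item[(M2)] $D-1$ has a tame right inverse on the bounded continuous sections of $L$.
\end{enumerate}
\end{defi}

By \eqref{schauder}, a model satisfies $\phi_0\in C^k_b$ for every $k$.

\begin{teo}\label{model}
For every $n\geq7$ there exists a model in $\R^n$.
\end{teo}

The proof requires three lemmas. Elements of $\CC^3$ are columns, and ${}^*$ denotes the conjugate transpose. Let $p,q,c_0,\psi$ be as in Lemma \ref{spinors}. Let $\eps>0$ be small and put $\eta:=c_0\eps^2/2$. We look for two functions $h_1,h_2$ and a row $a=(a_1,a_2,0)$ such that
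\begin{equation}\label{system}
(D-\tfrac12-\eta)h_1=0,\qquad (D-\tfrac12+\eta)a=aK,\qquad (D-\tfrac12-\eta+\tr K)h_2=0,
\end{equation}
where $K$ is the Hermitian $3\times3$ matrix
$$K:=\tfrac14S(\alpha^*\alpha),\qquad \alpha:=\eps h_1a.$$
The third row and the third column of $K$ vanish. It suffices to solve
$$h_1=p+\eta T_{1/2}h_1,\qquad a=(q,-p,0)+T_{1/2}(aK-\eta a),\qquad h_2=p+T_{1/2}\big((\eta-\tr K)h_2\big).$$
By Th. \ref{linear} and Lemma \ref{primitive}, the right-hand side is the sum of $(p,(q,-p,0),p)$ and $\eps^2$ times a fixed continuous polynomial map on $C^3_b$. For small $\eps$ the contraction principle gives a solution with
\begin{equation}\label{close}
|h_1-p|_3+|a-(q,-p,0)|_3+|h_2-p|_3\leq C\eps^2.
\end{equation}
From \eqref{close} and \eqref{mean} we obtain, uniformly on $\HH$,
\begin{equation}\label{trace}
\tr K=2\eta+\eps^2D\psi+O(\eps^4).
\end{equation}
Now define the columns
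$$k:=(-a_2,a_1,0)^T,\qquad e_3:=(0,0,1)^T,\qquad f:=h_2k+q^2e_3.$$
Then $f=(p^2,pq,q^2)^T+O(\eps^2)$ in $C^3_b$, so $|f|$, $|a|$ and $|k|$ lie between positive constants independent of $\eps$. For every $2\times2$ matrix $X$ we have $JX^T=(\tr X-X)J$, with $J$ the rotation by a right angle. Hence the equation for $a$ gives
\begin{equation}\label{keq}
(D+K)k=(\tfrac12-\eta+\tr K)k.
\end{equation}
Together with \eqref{system} this yields
\begin{equation}\label{structure}
(D-1)\alpha=\alpha K,\qquad (D-1+K)f=0,\qquad af=\alpha f=0.
\end{equation}

We identify $\R^7$ with $\CC^3\oplus\R$. On the trivial bundle with this fibre we consider the metric connection
$$\nabla(s,\sigma):=\big(ds+Bs-\sigma\beta^*,\ d\sigma+\re(\beta s)\big),\qquad B:=iK\frac{dx}{y},\qquad \beta:=\alpha\varpi.$$
Note that $B$ is skew-Hermitian, $B(D)=K$ and $B(\Db)=-K$. By Lemma \ref{primitive},
\begin{equation}\label{curvB}
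dB+B\wedge B=\tfrac i4\,\alpha^*\alpha\,\mu.
\end{equation}

\begin{lemma}\label{construction}
The connection $\nabla$ is flat. Let $G:\HH\rightarrow\mathrm{SO}(7)$ satisfy $d(GV)=G\nabla V$ for all sections $V$. Then $G(f\varpi,0)=dF$ for a conformal harmonic immersion $F:\HH\rightarrow\R^7$.
\end{lemma}

\begin{proof}
The mixed components of the curvature of $\nabla$ are given by $d\beta+\beta\wedge B$ and its adjoint. They vanish because $(d\beta+\beta\wedge B)(D,\Db)=(D-1)\alpha-\alpha K=0$. The component acting on $\R$ vanishes by skew-symmetry. The component acting on $\CC^3$, evaluated on $(E_1,E_2)$, is
$$s\mapsto\tfrac i4\alpha^*\alpha s-\big(\beta^*(E_1)\re(\beta(E_2)s)-\beta^*(E_2)\re(\beta(E_1)s)\big).$$
Since $\beta(E_1)=-\frac i2\alpha$ and $\beta(E_2)=\frac12\alpha$, the term in brackets equals $\frac i4\alpha^*\alpha s$. So $\nabla$ is flat, and $G$ exists because $\HH$ is simply connected.

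The covariant exterior derivative of $(f\varpi,0)$ is $\big(d(f\varpi)+B\wedge f\varpi,\ \re(\beta\wedge f\varpi)\big)$. It vanishes by \eqref{closed} and \eqref{structure}. The same applies to $*(f\varpi,0)=(-if\varpi,0)$. Hence $G(f\varpi,0)$ is closed and coclosed, and so it is the differential of a harmonic map $F$. Finally $dF(E_1)=G(-\frac i2f,0)$ and $dF(E_2)=G(\frac12f,0)$ are orthogonal and have the same non-zero length.
\end{proof}

The normal fields of $F$ are the fields $V=G(s,\sigma)$ with $f^*s=0$. We denote by $\mathcal Ps$ the component of $(D+K)s$ that is Hermitian orthogonal to $f$.

\begin{lemma}\label{secondvar}
For every smooth compactly supported normal field $V=G(s,\sigma)$ we have
$$Q_F(V)=\int\Big(|\mathcal Ps-\sigma\alpha^*|^2+|d\sigma|^2-\tfrac12|\alpha|^2\sigma^2\Big).$$
\end{lemma}

\begin{proof}
A $\CC^3$-valued $1$-form $\tau$ satisfies $|\tau|^2=\frac12(|\tau(D)|^2+|\tau(\Db)|^2)$, and a real $1$-form $\tau$ satisfies $|\tau|=|\tau(\Db)|$. The first component of $\nabla(s,\sigma)$ takes the values $(D+K)s-\sigma\alpha^*$ on $D$ and $(\Db-K)s$ on $\Db$. The vector $\alpha^*$ is orthogonal to $f$ by \eqref{structure}. So is $(\Db-K)s$, as we see by applying $\Db$ to $f^*s=0$. Thus \eqref{QF} becomes
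$$Q_F(V)=\int\Big(\tfrac12|\mathcal Ps-\sigma\alpha^*|^2+\tfrac12|(\Db-K)s|^2-\tfrac12\big(|(D+K)s|^2-|\mathcal Ps|^2\big)+\big|\Db\sigma+\tfrac12\alpha s\big|^2\Big).$$
Integrating by parts with \eqref{basic} and using \eqref{curvB} we get
$$\|(\Db-K)s\|^2-\|(D+K)s\|^2=-\int s^*(dB+B\wedge B)(D,\Db)\,s=-\tfrac12\|\alpha s\|^2.$$
Therefore the terms $|\alpha s|^2$ cancel and
$$Q_F(V)=\int\Big(\tfrac12|\mathcal Ps-\sigma\alpha^*|^2+\tfrac12|\mathcal Ps|^2+|d\sigma|^2+\re\big((D\sigma)\,\alpha s\big)\Big).$$
By \eqref{structure} we have $(D-1)(\alpha s)=\alpha(D+K)s=\alpha\mathcal Ps$. So the last term integrates to $-\int\sigma\re(\alpha\mathcal Ps)$. Completing the square gives the formula.
\end{proof}

\begin{lemma}\label{gap}
If $\eps>0$ is small enough, there is a constant $C_\eps$ such that $\|s\|\leq C_\eps\|\mathcal Ps\|$ for all $s\in C^1_c(\HH,\CC^3)$ with $f^*s=0$.
\end{lemma}

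\begin{proof}
The vectors $k$, $e_3$, $a^*$ are orthogonal. Write
$$s=t_1k+t_2e_3+s_1\frac{a^*}{|a|^2},\qquad s_1=as,\qquad s_2:=q^2t_1-h_2t_2.$$
The equation $f^*s=0$ reads $\bar h_2|k|^2t_1+\bar q^2t_2=0$. With the definition of $s_2$ it forms a linear system for $(t_1,t_2)$ whose determinant has modulus $|f|^2$. Hence
\begin{equation}\label{s12}
|s|\leq C(|s_1|+|s_2|).
\end{equation}
By \eqref{system} and $af=0$ we have $(D-\frac12+\eta)s_1=a(D+K)s=a\mathcal Ps$. The first point of Th. \ref{linear} then gives
\begin{equation}\label{s1}
\eta\|s_1\|\leq C\|\mathcal Ps\|.
\end{equation}
Next, by \eqref{keq},
$$(D+K)s=\big((D+\tfrac12-\eta+\tr K)t_1\big)k+(Dt_2)e_3+(Ds_1)\frac{a^*}{|a|^2}+O(|s_1|).$$
The linear functional $s\mapsto s_2$ is defined on all of $\CC^3$, is uniformly bounded, and annihilates $f$ and $a^*$. Applying it to the last identity we get
$$q^2(D+\tfrac12-\eta+\tr K)t_1-h_2Dt_2=O(|\mathcal Ps|+|s_1|).$$
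Since $Dq^2=q^2$ and $h_2$ solves \eqref{system}, the left-hand side is $(D-\frac12-\eta+\tr K)s_2$. Put $\tilde s_2:=e^{\eps^2\psi}s_2$. Its modulus is comparable to $|s_2|$ because $\re\psi$ is bounded. By \eqref{trace},
$$(D-\tfrac12+\eta)\tilde s_2=O\big(|\mathcal Ps|+|s_1|+\eps^4|\tilde s_2|\big).$$
Using Th. \ref{linear} again we obtain $(\eta-C\eps^4)\|\tilde s_2\|\leq C(\|\mathcal Ps\|+\|s_1\|)$, with $C$ independent of $\eps$. Since $\eta=c_0\eps^2/2$, the coefficient on the left is positive for small $\eps$. The lemma now follows from \eqref{s12} and \eqref{s1}.
\end{proof}

\begin{proof}[Proof of Th. \ref{model}]
Let $F$ be given by Lemma \ref{construction}, with $\eps$ small and fixed. Then $|\phi_0|$ is a constant multiple of $|f|$. We can assume $|\alpha|^2\leq\frac14$. Lemma \ref{secondvar} and \eqref{hardy} give
$$Q_F(V)\geq\|\mathcal Ps-\sigma\alpha^*\|^2+\tfrac18\|\sigma\|^2.$$
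So $Q_F(V)$ controls $\|\sigma\|^2$ and $\|\mathcal Ps\|^2$, and (M1) follows from Lemma \ref{gap}.

To prove (M2) we work in the frame $G$, in which $D$ becomes $\nabla_D=D+O(\eps)$. The complexification of $\CC^3\oplus\R$ consists of the triples $(s,t,\sigma)$, with $s$ a column, $t$ a row and $\sigma\in\CC$. The real vectors are those with $t=s^*$ and $\sigma\in\R$, and the quadratic form is $ts+\sigma^2$. In these terms $\phi_0=(f,0,0)$ and $L=\{tf=0\}$.

The rows $b_1=(q,-p,0)$ and $b_2=(0,q,-p)$ are uniformly independent, because their cross product is $(p^2,pq,q^2)$. They satisfy $Db_j=\frac12b_j$ and $|b_jf|_1=O(\eps^2)$. Consider the four constant basis vectors of the $s$ and $\sigma$ components, together with the two rows $b_j-(b_jf)f^*/|f|^2$ in the $t$ component. They form a $C^1$ frame of $L$ which is bounded and uniformly independent. In this frame
$$\nabla_D-1=D-\Lambda+O(\eps),\qquad \Lambda=\mathrm{diag}(1,1,1,1,\tfrac12,\tfrac12).$$
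Now (M2) follows from the third point of Th. \ref{linear}.

For $n>7$ we compose $F$ with the inclusion $\R^7\subset\R^n$. The new components decouple from the old ones. For them (M1) is \eqref{hardy} and (M2) is provided by $T_1$.
\end{proof}

\begin{rem}
For $\eps=0$ the map $F$ is a holomorphic curve in $\CC^3$, and $\mathcal P$ is equivalent to two copies of the Dirac operator $D-\frac12$. This is exactly the weight at which the first point of Th. \ref{linear} gives no information. The seventh dimension allows the complex $3$-space containing the tangent plane to rotate slowly, and this lowers both weights to $\frac12-\eta$.
\end{rem}

We now move a model into a curved manifold. The scale at which this is done is a function $\ell$, which may vary from point to point.

\begin{teo}\label{transplant}
Let $F:\HH\rightarrow\R^n$ be a model. There exist $\delta,c,C>0$, depending only on $F$, with the following property. Let $(M,g)$ be a complete $n$-dimensional Riemannian manifold and let $\ell:M\rightarrow(0,1]$ be a smooth function such that
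\begin{equation}\label{scale}
|\nabla\ell|+|\nabla^2\ell|+\ell^2|R|+\ell^3|\nabla R|\leq\delta.
\end{equation}
Then for every $x_0\in M$ and every $2$-plane $\pi\subset T_{x_0}M$ there is a conformal minimal immersion $u:\HH\rightarrow(M,g)$ such that $u(o)=x_0$, $du(T_o\HH)=\pi$,
\begin{equation}\label{conclusion}
c\,(\ell\circ u)^2g_\HH\leq u^*g\leq C(\ell\circ u)^2g_\HH,\qquad |A|\leq\frac{C}{\ell\circ u}\qquad\text{and}\qquad Q_u(V)\geq c\int|V|^2\mu
\end{equation}
for all compactly supported normal fields $V$.
\end{teo}

The map $u$ will not be close to $F$ in any chart. What stays close to $dF$ is the differential of $u$, rescaled and read in a suitable moving frame. Until the end of the proof, constants depend only on $F$, and $\delta$ is small in terms of them.

Let $\theta$ be an $\R^n$-valued $1$-form on $\HH$ with $|\theta-dF|_1\leq1$, and let $e_0:\R^n\rightarrow T_{x_0}M$ be a linear isometry. We write $\theta_r=\theta(\partial_r)$ and $\theta_\vartheta=\theta(\partial_\vartheta)$, and likewise for other forms. We define $u:\HH\rightarrow M$ and an orthonormal frame $e:\R^n\rightarrow T_uM$ along $u$ by solving, on each geodesic ray from $o$,
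\begin{equation}\label{develop}
\partial_ru=\ell(u)\,e\theta_r,\qquad \nabla_re=0,\qquad (u,e)(o)=(x_0,e_0).
\end{equation}
The solution exists for all $r$, since its speed is bounded and $M$ is complete. It is of class $C^1$ on $\HH$, as we see by writing \eqref{develop} along the curves $t\mapsto\exp_o(t\zeta)$ with $\zeta$ as a parameter. For $v,v'\in\R^n$ put
$$\lambda(v):=d\ell(ev)\in\R,\qquad \rho(v,v'):=\ell(u)^2\,e^{-1}R(ev,ev')e\in\mathfrak{so}(n),$$
and define the matrix valued $1$-forms
\begin{equation}\label{omega}
\omega^0:=I\big(\rho(\theta(E_1),\theta(E_2))\big),\qquad \omega:=\omega^0+\lambda(\theta)\,\mathrm{Id}.
\end{equation}

\begin{lemma}\label{development}
In the above setting:
\begin{enumerate}
\item $|\omega^0|_1+|\omega|_1\leq C\delta$.
\item If $\theta$ varies continuously in $C^1_{\mathrm{loc}}$ and $e_0$ varies continuously, then $\omega$ varies continuously in $C^0_{\mathrm{loc}}$.
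\item If $d\theta+\omega\wedge\theta=0$, then $du=\ell(u)\,e\theta$ and $\nabla e=e\omega^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Y:=\ell(u)^{-1}e^{-1}\partial_\vartheta u$ and $\Omega:=e^{-1}\nabla_\vartheta e$. We differentiate \eqref{develop} in $\vartheta$ and use $\nabla_r\partial_\vartheta u=\nabla_\vartheta\partial_ru$ and $\nabla_r\nabla_\vartheta e=R(\partial_ru,\partial_\vartheta u)e$. This gives
\begin{equation}\label{jacobi}
\partial_rY=\partial_\vartheta\theta_r+\Omega\theta_r+\lambda(Y)\theta_r-\lambda(\theta_r)Y,\qquad \partial_r\Omega=\rho(\theta_r,Y),
\end{equation}
with $Y=0$ and $\Omega=0$ at $r=0$. We have $|\theta_r|\leq C$, $|\partial_\vartheta\theta_r|\leq C\cosh r$ and $|\lambda|+|\rho|\leq C\delta$. So $N:=|Y|+\delta^{-1/2}|\Omega|$ satisfies, for almost every $r$,
$$\partial_rN\leq C\cosh r+C\sqrt\delta\,N\leq C\cosh r+\tfrac12N.$$
It follows that
$$N\leq C\int_0^re^{(r-t)/2}\cosh t\,dt\leq4C\sinh r.$$
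Since $|\partial_\vartheta|=\sinh r$, we conclude that $|du|\leq C\ell(u)$ and $|\nabla e|\leq C$ on all of $\HH$. Together with \eqref{scale} this gives $|\lambda|_1+|\rho|_1\leq C\delta$. The first point now follows from Lemma \ref{primitive}. The second point follows from the continuous dependence of the solution of \eqref{develop} on the data.

For the third point, note that $\omega^0_r=0$ and $\partial_r\omega^0_\vartheta=\rho(\theta_r,\theta_\vartheta)$. The equation $d\theta+\omega\wedge\theta=0$, evaluated on $(\partial_r,\partial_\vartheta)$, reads
$$\partial_r\theta_\vartheta=\partial_\vartheta\theta_r+\omega^0_\vartheta\theta_r+\lambda(\theta_\vartheta)\theta_r-\lambda(\theta_r)\theta_\vartheta.$$
Thus $(\theta_\vartheta,\omega^0_\vartheta)$ solves the linear system \eqref{jacobi} and vanishes at $r=0$. By uniqueness $Y=\theta_\vartheta$ and $\Omega=\omega^0_\vartheta$. The radial components agree by \eqref{develop}.
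\end{proof}

We now choose $e_0$ as a function of $\theta$, for $\theta$ close to $dF$. Apply the Gram--Schmidt process to the vectors $\theta_o(E_1)$, $\theta_o(E_2)$, followed by a fixed basis of the normal space of $F$ at $o$. Let $e_0$ send the resulting basis to a fixed orthonormal basis of $T_{x_0}M$ whose first two vectors span $\pi$. Then $e_0$ depends continuously on $\theta$ and maps $\theta(T_o\HH)$ to $\pi$.

\begin{lemma}\label{fixed}
There exists $\phi:\HH\rightarrow\CC^n$ with $|\phi-\phi_0|_1\leq C\delta$ such that
$$\phi\cdot\phi=0\qquad\text{and}\qquad\big(D-1+\omega(D)\big)\phi=0,$$
where $\omega$ is the form associated by \eqref{omega} to $\theta=2\re(\phi\varpi)$.
\end{lemma}

\begin{proof}
Since $\bar\phi_0\cdot\phi_0=|\phi_0|^2$, we have $\CC^n=L\oplus\CC\bar\phi_0$. Let $\Pi$ be the projection onto $L$ and let $T$ be the right inverse in (M2). Let $\mathcal K$ be the set of sections $\xi$ of $L$ with $|\xi|_{1,1/2}\leq\sqrt\delta$. It is a compact convex subset of the Fr\'echet space $C^1_{\mathrm{loc}}(\HH,\CC^n)$. For $\xi\in\mathcal K$ put
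$$\phi:=\phi_0+\xi+\kappa\bar\phi_0,\qquad \kappa:=-\frac{\xi\cdot\xi}{2(|\phi_0|^2+\xi\cdot\bar\phi_0)}.$$
Then $\phi\cdot\phi=0$ and $|\kappa|_1\leq C\delta$. Since $dF=2\re(\phi_0\varpi)$, Lemma \ref{development} applies to $\theta=2\re(\phi\varpi)$. With the corresponding $\omega$ we define
$$\Phi(\xi):=-T\,\Pi\big(\kappa\,D\bar\phi_0+\omega(D)\phi\big).$$
The argument of $T$ has norm at most $C\delta$ in $C^1_b$. By \eqref{schauder} we get $|\Phi(\xi)|_{1,1/2}\leq C\delta\leq\sqrt\delta$, so $\Phi$ maps $\mathcal K$ to itself. If $\xi_j\rightarrow\xi$ in $\mathcal K$, then $\Phi(\xi_j)\rightarrow\Phi(\xi)$ locally uniformly, by the second point of Lemma \ref{development} and the tameness of $T$. As $\mathcal K$ is compact, the convergence holds in $C^1_{\mathrm{loc}}$. The Schauder--Tychonoff theorem, which states that a continuous self-map of a non-empty compact convex subset of a locally convex space has a fixed point, now gives $\xi=\Phi(\xi)$. In particular $|\phi-\phi_0|_1\leq C\delta$.

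For this $\xi$ let $Z:=(D-1+\omega(D))\phi$. Then
$$\Pi Z=(D-1)\xi+\Pi\big(\kappa\,D\bar\phi_0+\omega(D)\phi\big)=0,$$
so $Z$ is a multiple of $\bar\phi_0$. On the other hand $Z\cdot\phi=0$, because $\phi\cdot\phi=0$ and $\omega$ takes values in $\mathfrak{so}(n)\oplus\R\,\mathrm{Id}$. Since $\bar\phi_0\cdot\phi\neq0$ we conclude that $Z=0$.
\end{proof}

\begin{proof}[Proof of Th. \ref{transplant}]
Let $\phi$, $\theta$ and $\omega$ be as in Lemma \ref{fixed} and let $(u,e)$ solve \eqref{develop}. By \eqref{closed} we have $d(\phi\varpi)+\omega\wedge\phi\varpi=0$, and taking real parts gives $d\theta+\omega\wedge\theta=0$. Lemma \ref{development} then yields
$$du=\ell(u)\,e\theta,\qquad \nabla e=e\omega^0,\qquad d\log\ell(u)=\lambda(\theta).$$
In particular $u$ is of class $C^2$ and $\Db u=\ell(u)e\phi$. As $\phi\cdot\phi=0$ and $\phi$ is uniformly close to $\phi_0$, the map $u$ is a conformal immersion and satisfies the first estimate in \eqref{conclusion}. Its tension field is
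$$(\nabla_D-1)\Db u=\ell(u)\,e\,\big(D-1+\omega(D)\big)\phi=0.$$
So $u$ is harmonic, hence smooth and minimal. By the choice of $e_0$ it is tangent to $\pi$ at $x_0$.

Let $P$ and $P_0$ be the orthogonal projections of $\R^n$ onto the images of $\theta$ and $dF$. We have $|P_0|_1\leq C$ and $|P-P_0|_1\leq C\delta$. The tangent projection of $u$ is $ePe^{-1}$, so its covariant derivative is bounded w.r.t. $g_\HH$. This is the second estimate in \eqref{conclusion}.

It remains to prove stability. If $v_0$ is a compactly supported normal field of $F$, then $P_0dv_0=-(dP_0)v_0$, and so $Q_F(v_0)\geq\|dv_0\|^2-C\|v_0\|^2$. Combining this with (M1) we get
\begin{equation}\label{coercive}
Q_F(v_0)\geq c\,\|v_0\|^2_{W^{1,2}},\qquad \|v_0\|^2_{W^{1,2}}:=\|v_0\|^2+\|dv_0\|^2.
\end{equation}
By density this holds for $v_0$ of class $C^1$. Now let $V=ev$ be a compactly supported normal field of $u$, so that $Pv=0$. By conformal invariance
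$$Q_u(V)=\int\Big(|(1-P)(dv+\omega^0v)|^2-|P(dv+\omega^0v)|^2-\sum_{j=1}^2\big\langle\rho(v,\theta(E_j))\theta(E_j),v\big\rangle\Big).$$
Put $v_0:=(1-P_0)v$. Then $v-v_0=(P_0-P)v$, and therefore $\|v-v_0\|_{W^{1,2}}\leq C\delta\|v\|_{W^{1,2}}$. Since $P-P_0$, $\omega^0$ and $\rho$ are all bounded by $C\delta$, a comparison with \eqref{QF} gives
$$|Q_u(V)-Q_F(v_0)|\leq C\delta\|v\|^2_{W^{1,2}}.$$
For small $\delta$, this and \eqref{coercive} imply $Q_u(V)\geq\frac c2\|v\|^2_{W^{1,2}}$.
\end{proof}

\begin{proof}[Proof of Th. \ref{main}]
Fix a model in $\R^n$, which exists by Th. \ref{model}, and let $\delta,c,C$ be as in Th. \ref{transplant}. Let $\{\chi_j\}$ be a locally finite partition of unity on $M$ with compact supports. If the numbers $t_j>0$ are small enough, then $\ell:=\sum_jt_j\chi_j$ satisfies $0<\ell\leq1$, \eqref{scale} and $C\ell^2W\leq c$. If $M$ is closed we take $\ell$ to be a small constant instead. Let $u$ be given by Th. \ref{transplant}. The two numbered statements follow from \eqref{conclusion}.

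Suppose that a path in $\HH$ has finite length w.r.t. $u^*g$. As $M$ is complete, its image under $u$ stays in a compact set, on which $\ell$ is bounded below. By \eqref{conclusion} the path has finite hyperbolic length, so it is not divergent. Hence $u^*g$ is complete.

Finally, on a surface both harmonicity and the $L^2$-norm of a $1$-form are conformally invariant. Identifying $\HH$ with the unit disc with coordinate $w$, the forms $\re(w^jdw)$, $j\geq0$, are therefore linearly independent $L^2$-harmonic forms for $u^*g$.
\end{proof}

\section{Examples}

\subsection{Round spheres}

Taking $M=\Sp^n$ in Th. \ref{main} we obtain:

\begin{cor}\label{round}
Let $n\geq7$ and $\Lambda>0$. There exists a complete minimal immersion $\R^2\rightarrow\Sp^n$, with bounded second fundamental form, whose stability operator has spectrum contained in $[\Lambda,\infty)$.
\end{cor}

Exponential growth cannot be avoided here. Let $\Sigma^m\rightarrow\Sp^n$ be any stable minimal immersion with $m<n$. Test \eqref{Q} with the fields $\varphi\,b^\perp$ of \cite{Simons}, where $\varphi\in C^\infty_c(\Sigma)$ and $b$ runs through an orthonormal basis of $\R^{n+1}$. Summing gives $\int_\Sigma|d\varphi|^2\geq m\int_\Sigma\varphi^2$, which on a complete manifold forces exponential volume growth.

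\subsection{Pinched manifolds, products and Berger spheres}

The ambient spaces considered in \cite{BP} are pinched manifolds, manifolds with non-negative curvature operator such as $\mathbb{CP}^k$ and $\Sp^j\times\R^k$, and Berger spheres. Th. \ref{main} applies to all of them, when they are complete and of dimension at least seven. Each contains a complete stable minimal surface with infinitely many independent $L^2$-harmonic $1$-forms, whatever the pinching constant or the Berger parameter.

\subsection{Positive isotropic curvature}

In a $3$-manifold whose scalar curvature is bounded below by a positive constant, every point of a stable minimal disc lies within a bounded intrinsic distance from the boundary \cite{SY2}. In higher codimension the curvature that enters the second variation of a surface is the isotropic curvature of Micallef and Moore \cite{MM}. The analogous bound fails even for the round metric.

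\begin{cor}\label{pic}
Let $n\geq7$. For every $d>0$ the unit sphere $\Sp^n$, which has positive isotropic curvature, contains a compact, stable, minimally immersed disc with a point at intrinsic distance greater than $d$ from the boundary. The same is true in every complete $n$-manifold.
\end{cor}

\begin{proof}
Restrict the immersion of Th. \ref{main} to a large closed hyperbolic disc centred at $o$.
\end{proof}

\begin{rem}
Cor. \ref{pic} concerns stable discs and the intrinsic distance. It says nothing about discs of least area, nor about the filling radius or the fundamental group of manifolds with positive isotropic curvature.
\end{rem}

\section{Stable minimal submanifolds of higher dimension}

Since the spectral gap in Cor. \ref{round} is arbitrarily large, it can absorb the instability of any compact factor.

\begin{teo}\label{product}
Let $\iota:Y\rightarrow\Sp^d$ be a minimal immersion of a closed connected manifold of dimension $j$, with $1\leq j\leq d$. Put $m=j+2$, $c_1=\sqrt{2/m}$ and $c_2=\sqrt{j/m}$. Then there exists a conformal minimal immersion $u:\HH\rightarrow\Sp^7$ such that
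$$\Psi:\HH\times Y\rightarrow\Sp^{d+8}\subset\R^8\times\R^{d+1},\qquad \Psi=(c_1u,c_2\iota),$$
is a complete stable minimal immersion with bounded second fundamental form. If $b_{p-1}(Y)\neq0$, its space of $L^2$-harmonic $p$-forms is infinite dimensional.
\end{teo}

\begin{proof}
Let $u$ be given by Th. \ref{transplant} for a small constant $\ell$. The constants below do not depend on $\ell$. The induced metric is the product $c_1^2\,u^*g+c_2^2\,\iota^*g$, which is complete. The Laplacian of $\Psi$ for this metric is $-m\Psi$, so $\Psi$ is minimal.

The normal bundle of $\Psi$ is the orthogonal sum $N_u\oplus N'$. Here $N_u$ is the normal bundle of $u$, and $N'$ is spanned by the normal bundle of $\iota$ and the vector $(c_2u,-c_1\iota)$. The derivative of a section of $N_u$ lies in $\R^8$ and is orthogonal to $u$, so the splitting is parallel. Write a compactly supported normal field as $V=V_1+V'$.

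The shape operator of $V_1$ is $c_1^{-1}A^u_{V_1}$ on $T\HH$ and zero on $TY$, where $A^u$ refers to $u$. The shape operator of $V'$ is a multiple of the identity on $T\HH$, and $|A_{V'}|\leq C|V'|$. In particular $\Psi$ has bounded second fundamental form. Since $A^u_{V_1}$ is trace-free, $|A_V|^2=c_1^{-2}|A^u_{V_1}|^2+|A_{V'}|^2$. Discarding the derivatives along $Y$ and applying Kato's inequality to $V'$ we get
$$Q_\Psi(V)\geq\int_{\HH\times Y}\Big(c_1^{-2}\big(|\nabla^\perp V_1|^2-|A^u_{V_1}|^2+\big|d|V'|\big|^2\big)-C|V|^2\Big)\dvol_{\Psi^*g},$$
where on the right the derivatives are taken along $\HH$ and measured with $u^*g$. On each slice $\HH\times\{y\}$, \eqref{conclusion} and \eqref{hardy} give
$$\int_\HH\big(|\nabla^\perp V_1|^2-|A^u_{V_1}|^2+\big|d|V'|\big|^2\big)\dvol_{u^*g}\geq Q_u(V_1)+\tfrac14\int|V'|^2\mu\geq\frac{c}{\ell^2}\int_\HH|V|^2\dvol_{u^*g}.$$
So $\Psi$ is stable if $\ell$ is small.

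Finally, the wedge product of an $L^2$-harmonic $1$-form on $(\HH,u^*g)$ and a non-zero harmonic $(p-1)$-form on $Y$ is an $L^2$-harmonic $p$-form on the product.
\end{proof}

\begin{proof}[Proof of Th. \ref{spheres}]
The case $m=2$ is contained in Th. \ref{main}. For $m\geq3$ we apply Th. \ref{product} with $d=m+k-8$. If $k\geq6$ we can take for $Y$ a totally geodesic $\Sp^{m-2}\subset\Sp^d$. This proves the first point, and also the second one for $p=1$ and $p=m-1$. If $k\geq7$ and $2\leq p\leq m-2$, we take for $Y$ the minimal Clifford hypersurface $\Sp^{p-1}\times\Sp^{m-p-1}\subset\Sp^{m-1}\subset\Sp^d$, which has $b_{p-1}(Y)\neq0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} C. Arezzo, M. J. Micallef, {\em Minimal surfaces in flat tori}, Geom. Funct. Anal. 10 (2000), 679--701.

\bibitem{BP} F. Bei, G. Pipoli, {\em $L^2$-harmonic forms and spinors on stable minimal hypersurfaces}, arXiv:2407.18836.

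\bibitem{Calabi} E. Calabi, {\em Minimal immersions of surfaces in Euclidean spheres}, J. Differential Geom. 1 (1967), 111--125.

\bibitem{CMR} G. Catino, P. Mastrolia, A. Roncoroni, {\em Two rigidity results for stable minimal hypersurfaces}, Geom. Funct. Anal. 34 (2024); arXiv:2209.10500.

\bibitem{CLS} O. Chodosh, C. Li, D. Stryker, {\em Complete stable minimal hypersurfaces in positively curved $4$-manifolds}, arXiv:2202.07708.

\bibitem{Fraser} A. M. Fraser, {\em Fundamental groups of manifolds with positive isotropic curvature}, Ann. of Math. 158 (2003), 345--354.

\bibitem{Gromov} M. Gromov, {\em Positive curvature, macroscopic dimension, spectral gaps and higher signatures}, in: Functional Analysis on the Eve of the 21st Century, Vol. II, Progr. Math. 132, Birkh\"auser, 1996, 1--213.

\bibitem{HLW} H. Hong, H. Li, G. Wang, {\em The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.

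\bibitem{LS} H. B. Lawson, J. Simons, {\em On stable currents and their application to global problems in real and complex geometry}, Ann. of Math. 98 (1973), 427--450.

\bibitem{MRS} D. Maximo, P. Reiser, D. Semola, {\em Ricci curvature and minimal hypersurfaces with large Betti numbers}, arXiv:2507.17305.

\bibitem{Micallef} M. J. Micallef, {\em Stable minimal surfaces in Euclidean space}, J. Differential Geom. 19 (1984), 57--84.

\bibitem{MM} M. J. Micallef, J. D. Moore, {\em Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes}, Ann. of Math. 127 (1988), 199--227.

\bibitem{Miyaoka} R. Miyaoka, {\em $L^2$ harmonic $1$-forms on a complete stable minimal hypersurface}, in: Geometry and Global Analysis, Tohoku Univ., Sendai, 1993, 289--293.

\bibitem{Palmer} B. Palmer, {\em Stability of minimal hypersurfaces}, Comment. Math. Helv. 66 (1991), 185--188.

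\bibitem{SY} R. Schoen, S.-T. Yau, {\em Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, in: Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982, 209--228.

\bibitem{SY2} R. Schoen, S.-T. Yau, {\em The existence of a black hole due to condensation of matter}, Comm. Math. Phys. 90 (1983), 575--579.

\bibitem{ShenYe} Y. Shen, R. Ye, {\em On stable minimal surfaces in manifolds of positive bi-Ricci curvatures}, Duke Math. J. 85 (1996), 109--116.

\bibitem{Simons} J. Simons, {\em Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968), 62--105.

\bibitem{Tanno} S. Tanno, {\em $L^2$ harmonic forms and stability of minimal hypersurfaces}, J. Math. Soc. Japan 48 (1996), 761--768.

\end{thebibliography}

\end{document}
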